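# Quillen's localization problem and the supports of modules of finite projective dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an excellent Cohen–Macaulay scheme of finite dimension over a field, with an ample line bundle. We determine the closed sets $Z$ for which the sheaves of finite projective dimension supported on $Z$ compute the fibre of $\mathbb K(X)\to\mathbb K(X\setminus Z)$. They are exactly the supports of such sheaves, and we characterize these supports by the positivity of finitely many Dutta multiplicities. As an application, the Peskine–Szpiro dimension inequality fails over normal isolated singularities, even for two modules of finite projective dimension, and it fails over a complete intersection of codimension two.

## 1. Introduction

Let $X$ be a noetherian scheme with an ample line bundle $\mathcal O(1)$. For a specialization-closed set $Z\subset X$, let $\mathbf H_Z$ be the exact category of coherent sheaves supported in $Z$ that have a finite locally free resolution. Let $\mathrm{Perf}_Z$ be the derived category of perfect complexes supported in $Z$, and let $\mathbb K(X\text{ on }Z)$ be its nonconnective K-theory.

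For closed $Z$, Thomason and Trobaugh [TT] identified $\mathbb K(X\text{ on }Z)$ with the fibre of $\mathbb K(X)\to\mathbb K(X\setminus Z)$. Quillen's localization problem (see [Man]) asks when sheaves suffice to describe this fibre.

### Previous results

The category $\mathbf H_Z$ is known to describe the fibre in the following cases.

- $Z$ is a Cartier divisor with affine complement [Ge, Gr], or more generally a regularly embedded subscheme [TT, 5.7], [Man].
- $Z$ is the closed point of a Cohen–Macaulay local ring [RS, SS].
- $Z$ has a *cofinal system* of thickenings of finite projective dimension. This is due to Krishnamoorthy and Sane [GaS, KrS] and is the most general result I know. In characteristic $p$, Frobenius produces such a system from one ideal of finite projective dimension.

These are only sufficient conditions. An example of Deligne [Ge] shows that localization can fail at a closed point that is not Cohen–Macaulay.

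A second question, going back to Peskine and Szpiro [PS], is which closed sets are supports of modules of finite projective dimension. They conjectured that $\dim M+\dim N\le\dim R$ whenever $R$ is local, $\operatorname{pd}M<\infty$ and $M\otimes N$ has finite length. Hochster [H] proved this for equicharacteristic hypersurfaces. Ma [Ma] recently disproved it in general, and KC [KC] disproved it with both modules of finite projective dimension. Their rings are reducible and are obtained by gluing.

### New results

We show that on Cohen–Macaulay schemes these two questions have the same answer, and we give that answer.

Let $\nu\colon\tilde X\to X$ be the normalization of $X_{\rm red}$. If $F\in\mathrm{Perf}_Z$ and $\xi$ is a generic point of $\nu^{-1}Z$, then $(\nu^*F)_\xi$ has finite length homology. Let $\mu_\xi(F)\in\mathbb Q$ be its Dutta multiplicity (see §2). When $\tilde X$ is regular at $\xi$, this is the alternating sum of the lengths of the homology modules.

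**Theorem A.** *Let $X$ be an excellent Cohen–Macaulay scheme of finite dimension over a field, with an ample line bundle. For a closed set $Z\subset X$, the following are equivalent.*

1. *The sequence $\mathbb K(\mathbf H_Z)\to\mathbb K(X)\to\mathbb K(X\setminus Z)$ is a fibre sequence; that is, $\mathbb K(\mathbf H_Z)\to\mathbb K(X\text{ on }Z)$ is an equivalence.*
2. *The functor $D^b(\mathbf H_Z)\to\mathrm{Perf}_Z$ is an equivalence.*
3. *Every coherent sheaf supported in $Z$ is a quotient of an object of $\mathbf H_Z$.*
4. *Some object of $\mathbf H_Z$ has support exactly $Z$.*
5. *There is $F\in\mathrm{Perf}_Z$ with $\mu_\xi(F)>0$ at every generic point $\xi$ of $\nu^{-1}Z$.*

*For arbitrary $Z$, let $Z^\circ$ be the union of the supports of the objects of $\mathbf H_Z$. Then $D^b(\mathbf H_Z)\simeq\mathrm{Perf}_{Z^\circ}$. Thus the functor in (2) is always fully faithful, and $\mathbb K(\mathbf H_Z)\simeq\mathbb K(X\text{ on }Z^\circ)$.*

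The scheme need not be reduced or of finite type. To my knowledge, (4)⇒(2) is new even for a perfect ideal in characteristic zero. It is false without the Cohen–Macaulay hypothesis (§8).

The substitute for Frobenius is the following local theorem, which holds in every characteristic. For a local ring $A$, write $K_n^{\rm fl}(A)$ for K-theory with support at the closed point. Call a class in $K_0^{\rm fl}(A)$ *effective* if it is the class of a module of finite length and finite projective dimension. Call $c$ *big* if, for each class $g$, the class $nc-g$ is effective for all sufficiently divisible $n>0$.

**Theorem B.** *Let $A$ be a Cohen–Macaulay local ring of dimension $h$. Suppose that $c\in K_0^{\rm fl}(A)$ has Adams weight $h$ rationally, and that $\chi(c\otimes^{L}\hat A/P)>0$ for every minimal prime $P$ of $\hat A$. Then $c$ is big.*

For isolated singularities, condition (5) becomes a condition in the Chow group.

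**Corollary C.** *Let $R$ be a Cohen–Macaulay local ring, essentially of finite type over a field, with regular punctured spectrum. Let $Z$ be closed and equidimensional, with $0<\dim Z<\dim R$ and with components $Z_j$. Then (1)–(5) hold if and only if $\sum n_j[Z_j]=0$ in $CH_*(R)_{\mathbb Q}$ for some positive integers $n_j$.*

**Corollary D.** *Let $k$ be any field.*

*(a) Let $R$ be the local ring at the vertex of the Segre cone over $\mathbb P^1_k\times\mathbb P^{d-2}_k$, with $d\ge4$. It is a normal Cohen–Macaulay isolated singularity of dimension $d$. Every closed set of codimension at least two is the support of a module of finite projective dimension. The dimension inequality fails over $R$. There are even two modules of finite projective dimension, each of dimension $d-2$, whose supports meet only at the closed point; these violate the inequality by $d-4$ when $d\ge5$.*

*(b) The dimension inequality fails over the three-dimensional complete intersection*
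$$k[x_1,x_2,y_1,y_2,y_3]_{(x,y)}/(x_1y_1+x_2y_2,\ x_1y_2+x_2y_3).$$

The idea of extending a perfect complex by K-theory and then turning it into a module comes from Roberts and Srinivas [RS], who treated finite length modules. The moving argument in §3 is modelled on Kato and Saito [KaS]. The use of positive functionals in §5 follows Goodearl and Handelman [GH].

## 2. Tools

Modules are finitely generated. The height of a point is the dimension of its local ring. We write $Q(A)$ for the total quotient ring and $\ell$ for length.

We often use prime avoidance for cosets: if an ideal $I$ lies in none of finitely many primes, then every coset $x+I$ has an element outside all of them. It implies:

**(P)** If $q$ is a prime of a Cohen–Macaulay local ring $A$, every parameter ideal of $A_q$ is generated by an $A$-regular sequence.

Indeed, let $\mathfrak a\subset A$ be the contraction of the ideal, and modify its generators one at a time by elements of $\mathfrak aq$.

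**Lemma 2.1.** *Let $W\subset X$ be specialization-closed. Suppose every coherent sheaf supported in $W$ is a quotient of an object of $\mathbf H_W$. Then every object of $D^b_W(\mathrm{Coh}\,X)$ is isomorphic to a bounded above complex over $\mathbf H_W$, and $D^b(\mathbf H_W)\simeq\mathrm{Perf}_W$.*

*Proof.* We have $D^b(\mathrm{Coh}_W)\simeq D^b_W(\mathrm{Coh}\,X)$ by Artin–Rees [Ke2, 1.15]. The subcategory $\mathbf H_W\subset\mathrm{Coh}_W$ is closed under extensions and kernels of surjections. The hypothesis therefore gives bounded above resolutions, and it gives full faithfulness by [Ke1, 12.1]. If the resolved complex is perfect, a sufficiently distant soft truncation of the resolution has perfect last term, so it is a bounded complex over $\mathbf H_W$. ∎

In particular, the lemma applies to the closed point of a Cohen–Macaulay local ring.

### K-theory

We use the following results of Thomason and Trobaugh [TT, 5.2.2, 7.2, 7.4]; see also [B].

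**(K1)** K-theory with supports has localization sequences. In particular, if $W^i$ denotes the points of $W$ of height at least $i$, there are exact sequences
$$K_n(X\text{ on }W^{i+1})\to K_n(X\text{ on }W^i)\to\bigoplus_{p\in W,\ \operatorname{ht}p=i}K_n^{\rm fl}(\mathcal O_p).$$

**(K2)** Let $Y\subset Z$ be closed. A perfect complex on $X\setminus Y$ supported in $Z\setminus Y$ extends to $\mathrm{Perf}_Z$ if and only if its class comes from $K_0(X\text{ on }Z)$. Passing to the limit over $Y$, the same holds for a family of perfect complexes with finite length homology at the points of least height of $Z$.

Let $\psi=\psi^2$ be the Adams operation on K-theory with supports in degrees $\ge0$ [So, GS, Le].

**(A1)** It is additive and multiplicative. It commutes with pullback, enlargement of supports and boundary maps. It sends $[L]$ to $[L^2]$ for a line bundle $L$. For a section $y$ of $L$, it sends the Koszul class $[K(y)]$ to $[K(y^2)]$.

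For such a K-group $V$, let $V^{(j)}\subset V_{\mathbb Q}$ be the generalized eigenspace of $\psi$ for $2^j$, called the part of *weight* $j$. We say that $V$ has weights $\le n$ if $V_{\mathbb Q}=\bigoplus_{0\le j\le n}V^{(j)}$. On such groups the functor $V\mapsto V^{(j)}$ is exact. By (A1), multiplication by $[K(y)]$, for a function $y$, raises weight by one.

**(A2)** For a local ring $A$, the group $K_n(A)$ has weights $\le n$ [So, Théorème 1]. If the residue field is infinite, $K_n(A)^{(n)}$ is spanned by symbols $\{u_1,\dots,u_n\}$ of units.

The second assertion is [So, Théorème 2] for fields, and [NS] extends the proof to local rings. Namely, modulo symbols, the Hurewicz image of any rational class comes from $H_n(GL_{n-1}(A),\mathbb Q)$. The operation $\gamma^n$ kills such classes and is invertible in weight $n$.

Let $A$ be noetherian local of dimension $h\ge1$, with punctured spectrum $U$. For a prime $p$ of height $h-1$, let $\partial_p$ be the composite
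$$K_{n+1}^{\rm fl}(A_p)\to K_{n+1}(U)\to K_n^{\rm fl}(A).$$

**Lemma 2.2.** *For a noetherian local ring $A$ of dimension $h$ and $n\ge0$, the group $K_n^{\rm fl}(A)$ has weights $\le n+h$. If $h\ge1$, then*
$$K_n^{\rm fl}(A)^{(n+h)}=\sum_{\operatorname{ht}p=h-1}\partial_p\,K_{n+1}^{\rm fl}(A_p)^{(n+h)}.$$

*Proof.* For $h=0$ use (A2). For $h\ge1$, induction and (K1) show that $K_{n+1}(U)$ has weights $\le n+h$. They also show that its quotient by the contributions of the primes of height $h-1$ has weights $<n+h$. Now apply (A2) to the exact sequence $K_{n+1}(U)\to K_n^{\rm fl}(A)\to K_n(A)$. ∎

By (K1), it follows that $K_0(X\text{ on }Z)_{\mathbb Q}$ is the direct sum of its weight parts.

### Dutta multiplicity

For $A$ local of dimension $h$, the Dutta multiplicity of $c\in K_0^{\rm fl}(A)$ is
$$\chi_\infty(c)=\mathrm{ch}_h(c\otimes\hat A)\cap[\operatorname{Spec}\hat A],$$
where $\mathrm{ch}$ is the localized Chern character [R].

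**(D1)** $\chi_\infty(c)=\chi(c^{(h)})$.

This follows from the local Riemann–Roch formula $\chi(c)=\sum_j\mathrm{ch}_j(c)\cap\tau_j(\hat A)$, where $\tau_h(\hat A)=[\operatorname{Spec}\hat A]$, and the identity $\mathrm{ch}_j\psi=2^j\mathrm{ch}_j$ of [KR]. That identity does not depend on the construction of $\psi$. On a suitable projective birational model of an integral subscheme of positive dimension, the splitting principle writes $c$ as a signed sum of classes $[L][K(y)]$, and for these it follows from (A1).

**(D2)** (Roberts; Kurano–Roberts [KR, Theorem 1.2].) Suppose $A$ contains a field. If $0\to F_h\to\dots\to F_0\to0$ is a complex of finite free modules with nonzero homology of finite length, then $\chi_\infty(F)>0$.

The base field in Theorem A is used only to quote (D2).

## 3. Classes of top weight

**Proposition 3.1.** *Let $A$ be Cohen–Macaulay local of dimension $h\ge1$. Then $K_0^{\rm fl}(A)^{(h)}$ is spanned by the classes $[A/(x)]$, where $x$ is a system of parameters.*

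*Proof.* These classes have weight $h$ by (A1). Call an element of $K_n^{\rm fl}(A)$ *elementary* if it has the form
$$\partial_p\big([A_p/(x)]\cdot\{u_0,\dots,u_n\}\big),$$
where $\operatorname{ht}p=h-1$, $x$ is a system of parameters of $A_p$, and $u_i\in A_p^\times$.

When $n=0$, use (P) to take $x$ regular in $A$, and put $C=A/(x)$. Let $a/b\in Q(C)^\times$ equal $u_0$ at $p$ and $1$ at the other minimal primes. The elementary element is then $\pm([C/a]-[C/b])$. So it suffices to prove, for all $n\ge0$, that $K_n^{\rm fl}(A)^{(n+h)}$ lies in the span of the elementary elements.

We use induction on $h$. For $h=1$ this follows from Lemma 2.2 and (A2), because the residue fields at the minimal primes are infinite.

Let $h\ge2$. By Lemma 2.2 and induction, it suffices to treat
$$\partial_p\partial_q\big([A_q/(x)]\cdot\{a_0,\dots,a_{n+1}\}\big),$$
where $q\subset p$ have heights $h-2$ and $h-1$. Take $x$ regular in $A$ and put $S=A/(x)$, a Cohen–Macaulay ring of dimension two. Restriction of scalars from $S$ to $A$ preserves perfect complexes, commutes with boundary maps, and preserves elementary elements. We may therefore work over $S$.

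Extend each $a_i$ by $1$ at the other minimal primes of $S$. For a height one prime $r$ of $S$, let
$$\delta_r\colon K_{j+1}(Q(S))\to K_{j+1}(Q(S_r))\to K_j^{\rm fl}(S_r)$$
be the boundary map. Our element is $\partial_p\delta_p\{a_0,\dots,a_{n+1}\}$. The localization sequence of the punctured spectrum gives
$$\sum_r\partial_r\delta_r=0.\tag{3.1}$$

We need a continuity property: *for each $\alpha\in K_n^{\rm fl}(S_p)$ there is $N$ such that $\{u\}\alpha=0$ for all $u\in1+p^NS_p$.* By Lemma 2.1, $K_n^{\rm fl}(S_p)$ is $K_n$ of the category of modules of finite length and finite projective dimension. This category is the filtered union of its exact subcategories of modules killed by $p^N$, so $\alpha$ comes from one of them. On that subcategory the action of $K_1(S_p)$ factors through $K_1(S_p/p^NS_p)$, which proves the property.

Apply this with $\alpha$ the boundary of the symbol with $a_i$ omitted. We find that $\delta_p\{a_0,\dots,a_{n+1}\}$ is unchanged when $a_i$ is replaced by a sufficiently close $p$-adic approximation.

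Make such replacements successively, for $i=0,\dots,n+1$. At step $i$, also require the new $a_i$ to be close to $1$ at each height one prime $r\ne p$ at which an earlier entry is not a unit. This is possible by the Chinese remainder theorem in a one-dimensional semilocalization of $S$.

Now at each $r\ne p$ at most one entry is a nonunit. Write it as $a/b$, with $a,b$ nonzerodivisors of $S_r$. Then $\delta_r$ of the symbol is $\pm([S_r/a]-[S_r/b])$ times a symbol of units. So (3.1) expresses our element as a combination of elementary ones. ∎

## 4. Positive multiplicities

Let $(A,\mathfrak m)$ be Cohen–Macaulay local of dimension $h\ge1$. A *positive multiplicity* is a function $s$ from parameter ideals to $\mathbb R_{\ge0}$ such that
$$s(ab,y_2,\dots,y_h)=s(a,y_2,\dots,y_h)+s(b,y_2,\dots,y_h).$$
We give the unit ideal the value $0$. Hilbert–Samuel multiplicity is denoted by $e$.

**Proposition 4.1.** *Every positive multiplicity has the form $s(x)=\sum_Pw_P\,e(x;\hat A/P)$ for unique real numbers $w_P\ge0$, where $P$ runs over the minimal primes of $\hat A$.*

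*Proof.* Parameter ideals of $A$ and $\hat A$ correspond, and the displayed relation passes to $\hat A$ by approximation. So assume that $A$ is complete.

**Step 0: independence.** We show that if $\sum w_Pe(x;A/P)\ge0$ for all systems of parameters $x$, then every $w_P\ge0$. In particular, the functions $e(-;A/P)$ are linearly independent.

Fix $P$. Choose part of a system of parameters $z=z_1,\dots,z_{h-1}$ such that $P+P'+(z)$ is $\mathfrak m$-primary for every minimal prime $P'\ne P$. Choose $g\in\mathfrak m$ vanishing on exactly those components of the curve $V(z)$ that lie in $V(P)$. Choose $g'\in\mathfrak m$ vanishing on exactly the other components.

By the associativity formula, $e(z,g+g'^N;A/P)$ is a positive constant times $N$, while $e(z,g+g'^N;A/P')$ is independent of $N$. Letting $N\to\infty$ gives $w_P\ge0$.

It remains to prove existence, which we do by induction on $h$.

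**Step 1: dimension one.** Both $s$ and the $e(-;A/P)$ extend to homomorphisms on $Q(A)^\times$. The latter are positive multiples of the valuations given by the normalizations of the $A/P$.

If all these valuations vanish on $f$, then $A[f,f^{-1}]$ is finite over $A$. So there is a nonzerodivisor $g$ with $gf^n\in A$ for all $n\in\mathbb Z$. Then $s(g)+ns(f)\ge0$ for all $n$, whence $s(f)=0$. Thus $s$ is a linear combination of the $e(-;A/P)$.

**Step 2: coefficients along divisors.** Let $h\ge2$. For a nonzerodivisor $a\in\mathfrak m$, induction applied to $A/a$ gives
$$s(a,y)=\sum_{\operatorname{ht}p=1}w(a,p)\,e(y;A/p),\tag{4.1}$$
where $w(a,p)\ge0$, and $w(a,p)=0$ if $a\notin p$. By Step 0 applied to $A/aa'$, we have $w(aa',p)=w(a,p)+w(a',p)$. So $w(-,p)$ extends to a homomorphism on $Q(A)^\times$. It is nonnegative on elements that lie in $A_p$, since these have a denominator outside $p$.

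Call $p$ *good* if $(A_p)_{\rm red}$ is a discrete valuation ring, and *bad* otherwise. There are finitely many bad primes. If $p$ is good and $\operatorname{ord}_pf=0$, then $A_p[f,f^{-1}]$ is finite over $A_p$, and the argument of Step 1 gives $w(f,p)=0$. Hence, for good $p$,
$$w(a,p)=w(p)\operatorname{ord}_p(a)\quad\text{for some }w(p)\ge0.$$

It suffices to prove the following.

$(*)$ *For each minimal prime $P$, the number $w(p)$ takes the same value $w_P$ on all good $p\supset P$.*

Indeed, every parameter ideal has generators $a,y$ with $a$ in no bad prime, and then (4.1) becomes $\sum_Pw_Pe(a,y;A/P)$.

Fix $P$ and good primes $p_1,p_2\supset P$. Let $\tilde A$ be the normalization of $A/P$. It is a complete normal local domain; let $L$ be its fraction field. We identify good primes containing $P$ with the corresponding primes of $\tilde A$.

**Step 3: proof of $(*)$ for $h=2$.** Let $v_p$ be the order function of the one-dimensional domain $A/p$. Suppose that $a,b\in Q(A)^\times$ are units at the bad primes, and that at every height one prime at least one of them is a unit. We claim that
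$$\sum_pw(p)\operatorname{ord}_p(a)\,v_p(b)=\sum_pw(p)\operatorname{ord}_p(b)\,v_p(a),\tag{4.2}$$
where terms with $\operatorname{ord}_p=0$ are omitted. By prime avoidance, write $a=a_1/a_2$ and $b=b_1/b_2$ with nonzerodivisors in no bad prime, such that no height one prime contains both $a_1a_2$ and $b_1b_2$. Then (4.2) follows from (4.1) and the symmetry $s(a_i,b_j)=s(b_j,a_i)$.

*A regular model.* By Lipman's theorem [Li] and embedded resolution of curves, $\operatorname{Spec}\tilde A$ has a regular projective birational model with the following property: its closed fibre is a curve which, together with $p_1$, $p_2$ and the curves over bad primes, has simple normal crossings. The closed fibre is connected, by Zariski's connectedness theorem.

Blow up the points where the bad curves meet the closed fibre, and call the result $Y$. Let $E_j$ be the components of the closed fibre of $Y$. The strict transform $E^\circ$ of the previous closed fibre is connected, meets $p_1$ and $p_2$, and misses the bad curves.

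Call a divisor *vertical* if it is a combination of the $E_j$, and *horizontal* if it involves none of them. A horizontal prime divisor has exactly one closed point, because $\tilde A$ is complete. Intersection numbers are computed with lengths over $A$.

*Admissible functions.* Let $B$ be a large multiple of the sum of the bad curves on $Y$. Call $a\in L^\times$ *admissible* if it is regular near $B$ and $a|_B=1$. Write $\operatorname{div}a=H_a+V_a$ for its horizontal and vertical parts. We take the multiple large enough, relative to the conductor, that $(a,1,\dots,1)\in Q(A_{\rm red})$ is a unit at every bad prime whenever $a$ is admissible.

For $H$ horizontal and disjoint from $B$, and $V$ vertical, put
$$\langle H,V\rangle=\sum_pw(p)\operatorname{ord}_p(H)\,(p\cdot V).$$
If $a,b$ are admissible and $H_a,H_b$ have disjoint supports, then
$$\langle H_a,V_b\rangle=\langle H_b,V_a\rangle.\tag{4.3}$$
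To see this, lift $(a,1,\dots,1)$ to $Q(A)^\times$ so that the lift is a unit at the bad primes and at the components of $H_b$. Then lift $(b,1,\dots,1)$ so that it is a unit at the bad primes and at the height one primes where the first lift is not. Both lifts are obtained by lifting a numerator and denominator that avoid the specified primes. Now apply (4.2), noting that $v_p(b)=p\cdot V_b$ for a component $p$ of $H_a$, and symmetrically.

*There are enough admissible functions.* Given $E_i\subset E^\circ$ and a finite set $\Sigma$ of closed points, there is an admissible $b$ with $V_b=E_i$ and $H_b$ disjoint from $\Sigma$.

Indeed, enlarge $\Sigma$ to contain the closed points of $B$ and a point of each $E_j$. In the semilocal ring of $Y$ at $\Sigma$, the divisor $E_i$ has an equation $b$, and $b$ is a unit on $B$. Units lift along surjections of semilocal rings, so we may rescale to get $b|_B=1$.

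By (4.3), it follows that $\langle H_a,E_i\rangle=0$ whenever $a$ is admissible and $V_a=0$.

*Positivity.* Fix $E_i\subset E^\circ$. We claim that $H\cdot E_i>0$ implies $\langle H,E_i\rangle\ge0$.

For each $j$, choose a horizontal prime divisor $H_j$ whose closed point lies on $E_j$, on no other component, and not on $B$. For large $N$, the divisor $H'=H+N\sum_{j\ne i}H_j$ has positive degree on every $E_j$, so it is ample. By Serre vanishing, for large $n$ there is $a\in H^0(Y,\mathcal O(nH'))$ equal to $1$ on $B$ and at a chosen point of each $E_j$ outside $B$ and $H'$. Then $a$ is admissible, $V_a=0$ and $H_a+nH'\ge0$. Hence
$$n\langle H,E_i\rangle=\langle H_a+nH',E_i\rangle\ge0,$$
as claimed.

If $H\cdot E_i=0$, applying the claim to $H_i+nH$ for all $n\in\mathbb Z$ gives $\langle H,E_i\rangle=0$. Therefore $\langle H,E_i\rangle=w_i\,(H\cdot E_i)$ for a constant $w_i$.

*Conclusion.* For $E_i,E_j\subset E^\circ$, choose admissible $a,b$ with $V_a=E_i$, $V_b=E_j$ and disjoint horizontal parts. Since $H_a\cdot E_j=-E_i\cdot E_j=H_b\cdot E_i$, equation (4.3) gives
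$$(w_i-w_j)(E_i\cdot E_j)=0.$$
As $E^\circ$ is connected, all the $w_i$ are equal. Finally, $w(p)=w_i$ whenever a good $p$ disjoint from $B$ meets $E_i$. Thus $w(p_1)=w(p_2)$.

**Step 4: proof of $(*)$ for $h\ge3$.** First suppose that distinct height one primes $p,p'$ lie in a height two prime $q$ with $(A_q)_{\rm red}$ regular. Choose an $A$-regular sequence $a\in p$, $b\in p'$ whose terms generate $p$ and $p'$ in $(A_q)_{\rm red}$. This is possible by modifying generators by elements of $pq$ and $p'q$.

By (4.1) and the associativity formula, $z\mapsto s(a,b,z)$ is a combination of the multiplicities of $z$ on the components of $A/(a,b)$. The coefficient of $e(z;A/q)$ is $w(p)\,\ell(A_q/(p+p'))$. Exchanging $a$ and $b$ and using Step 0 gives $w(p)=w(p')$.

It remains to connect $p_1$ and $p_2$ by a chain of such pairs. Choose height two primes $q_1\supset p_1$ and $q_2\supset p_2$ in the regular locus of $A_{\rm red}$, and regard them as primes of $\tilde A$. Choose a hypersurface $\Delta\subset\operatorname{Spec}\tilde A$ that contains the preimage of the singular locus but contains neither $q_1$ nor $q_2$.

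Choose $\delta\in q_1\cap q_2$ of order exactly one along each component of $\Delta$. Only finitely many height two primes on $\Delta$ are singular points of $\tilde A/\delta$. Choose $g\in q_1\cap q_2$ outside these primes and outside the generic points of $\Delta$. Put $f=\delta+g^2$.

No component of $V(f)$ lies in $\Delta$, so all its components are good. Suppose a height two prime $r$ lies on $V(f)\cap\Delta$. Then $g\in r$, so $\tilde A_r$ is regular and $\delta\notin r^2\tilde A_r$. Hence $\tilde A_r/f$ is regular. Thus distinct components of $V(f)$ can meet at a height two prime only outside $\Delta$.

By Grothendieck's connectedness theorem [SGA2, XIII 2.1], any two components of $V(f)$ are joined by a chain of components in which consecutive members meet in dimension $h-2$. So $w$ is constant on these components. One of them passes through $q_1$ and one through $q_2$. Therefore $w(p_1)=w(p_2)$. ∎

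## 5. Proof of Theorem B

If $h=0$, then $K_0^{\rm fl}(A)=\mathbb Z[A]$ and the assertion is clear. Let $h\ge1$, fix a system of parameters $x$, and put $u=[A/(x)]$.

By Lemma 2.1, every class is a difference of effective classes. Every finite length module is a quotient of some $(A/(x_1^n,\dots,x_h^n))^r$, which has class $rn^hu$. Hence, for each class $g$, the class $ku-g$ is effective for all large $k$.

Let $G=K_0^{\rm fl}(A)_{\mathbb Q}$, and let $G_+$ be the cone of nonnegative rational multiples of effective classes. Define
$$\rho(g)=\inf\{t\in\mathbb Q: tu-g\in G_+\}.$$
This is finite, because $\rho(g)\ge\chi(g)/\chi(u)$, and it is sublinear. By the Hahn–Banach theorem there is a $\mathbb Q$-linear map $s\colon G\to\mathbb R$ with $s\le\rho$ and $s(-c)=\rho(-c)$. The inequality $s\le\rho$ forces $s\ge0$ on $G_+$ and $s(u)=1$.

So $s$ restricts to a positive multiplicity. By Propositions 4.1 and 3.1,
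$$s=\sum_Pw_P\,\chi(-\otimes^L\hat A/P)\quad\text{on }G^{(h)},$$
with $w_P\ge0$ not all zero. Hence $s(c)>0$, so $\rho(-c)<0$. This means that $c-\varepsilon u\in G_+$ for some rational $\varepsilon>0$.

After clearing denominators and torsion, $mc-m'u$ is effective for some positive integers $m,m'$. Since $ku-g$ is effective for large $k$, the class $c$ is big. ∎

## 6. From perfect complexes to sheaves

From now on $X$ is as in Theorem A. Call a specialization-closed set $W\subset X$ *rich* if it satisfies the following two conditions.

- **(R1)** Every coherent sheaf supported in $W$ is a quotient of an object of $\mathbf H_W$.
- **(R2)** For $p\in W$, every $\mathcal O_p$-module of finite length and finite projective dimension embeds in $M_p$ for some $M\in\mathbf H_W$.

We will clear denominators as follows. Let $F$ be perfect and $G\in D^b(\mathrm{Coh}\,X)$. A morphism $F_p\to G_p$ spreads to an affine open set $X_t$, where $t$ is a section of a power of $\mathcal O(1)$. After multiplication by a power of $t$, it extends to a morphism $F(-n)\to G$ [TT, 5.4.1].

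The same can be done simultaneously at finitely many generic points of a closed set containing $\operatorname{Supp}G$. Indeed, over the semilocal ring at these points the module of morphisms has finite length, so it is the product of its localizations.

**Lemma 6.1.** *Let $(A,\mathfrak m)$ be Cohen–Macaulay local, and let $F$ be perfect with $H^i(F)=0$ for $i<-j$. There are a module $T$ of finite length and finite projective dimension and a morphism $F\to T[j]$ that is injective on $\Gamma_{\mathfrak m}H^{-j}(F)$.*

*Proof.* Let $h=\dim A$, and let $U$ be the punctured spectrum. For every prime $q$ we have $\operatorname{depth}F_q\ge-j$. The Auslander–Buchsbaum formula gives $\operatorname{pd}F_q\le\operatorname{ht}q+j$. So $H^t(F^\vee)$ is supported in height at least $t-j$, and its support meets $U$ in dimension less than $h+j-t$.

Therefore $H^{h+j}(U,F^\vee)=0$, and $H^{h+j}_{\mathfrak m}(F^\vee)\to H^{h+j}(F^\vee)$ is surjective. The Koszul description of local cohomology now gives a morphism $T[-h-j]\to F^\vee$ that is surjective on $H^{h+j}$. Here $T=(A/(x))^r$ for a suitable system of parameters $x$.

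Since $T^\vee\cong T[-h]$, dualizing gives $F\to T[j]$ with fibre $F'$ of projective dimension less than $h+j$. Thus $\operatorname{depth}F'>-j$. So $H^{-j}(F')=\ker(H^{-j}(F)\to T)$ has no $\mathfrak m$-torsion. ∎

**Lemma 6.2.** *Let $W$ be rich and let $G$ be a coherent sheaf. Suppose there is a morphism $F\to G$ from a perfect complex that is an isomorphism at all points outside $W$. Then there is a surjection $M\to G$, with $M\in\mathbf H_X$, that is an isomorphism outside $W$.*

*Proof.* By Lemma 2.1, the cone of $F\to G$ is represented by a bounded above complex $T^\bullet$ over $\mathbf H_W$. Let $F'$ be the fibre of $G\to T^\bullet\to\sigma^{\le-1}T^\bullet$, where $\sigma$ denotes brutal truncation. The triangle $F\to F'\to\sigma^{\ge0}T^\bullet$ shows that $F'$ is perfect. Replacing $F$ by $F'$, we may assume that $H^i(F)=0$ for $i>0$ and that $H^0(F)\to G$ is surjective.

Suppose the lowest nonzero cohomology of $F$ is $H^{-j}(F)$, with $j\ge1$. It is supported in $W$. At each of its finitely many associated points, apply Lemma 6.1 and (R2), and clear denominators.

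Taking the direct sum gives a morphism $F\to N[j]$ with $N\in\mathbf H_W$. It is injective on $H^{-j}(F)$, since the kernel has no associated points. Its fibre $F''$ is perfect, has cohomology in degrees $[-j+1,0]$, and agrees with $F$ outside $W$. Moreover $H^0(F'')\to H^0(F)$ is surjective. After finitely many such steps we reach a sheaf. ∎

## 7. Proof of Theorem A

Because $X$ is excellent and Cohen–Macaulay, $\nu$ is finite and preserves heights. The points $\xi$ over $p\in X$ correspond to the minimal primes $P$ of $\hat{\mathcal O}_p$, and $\hat{\mathcal O}_\xi$ is the normalization of $\hat{\mathcal O}_p/P$. On classes of top weight in $K_0^{\rm fl}(\mathcal O_p)_{\mathbb Q}$ we have
$$\chi(-\otimes^L\hat{\mathcal O}_p/P)=[k(\xi):k(p)]\,\mu_\xi.\tag{7.1}$$
Indeed, by Proposition 3.1 it suffices to check this on Koszul classes, where it is the invariance of multiplicity under finite birational extensions.

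Call a closed set *positive* if it satisfies (5). It makes no difference to allow a class in $K_0(X\text{ on }Z)_{\mathbb Q}$ in place of $F$.

**Lemma 7.1.** *Let $Z$ be positive, let $p_1,\dots,p_r$ be its points of least height $i$, and put $W=Z\setminus\{p_1,\dots,p_r\}$. Every closed subset $Y$ of $X$ contained in $W$ lies in a positive closed set $Z'\subset W$.*

*Proof.* Let $b=\sum b^{(j)}$ be a class showing that $Z$ is positive. By Lemma 2.2, the class $\sum_{j>i}b^{(j)}$ vanishes at each $p_k$. By (K1), after enlarging $Y$ inside $W$, it comes from some $\beta\in K_0(X\text{ on }Y)_{\mathbb Q}$. Enlarge $Y$ again so that it contains $\nu(\xi)$ for every generic point $\xi$ of $\nu^{-1}Z$ of height greater than $i$.

Choose a section $y$ of a power of $\mathcal O(1)$ that vanishes on $Y$ and at no $p_k$. Put
$$Z'=Z\cap V(y),\qquad\gamma=b^{(i)}\cdot[K(y)]\in K_0(X\text{ on }Z')_{\mathbb Q}.$$
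Let $\xi$ be a generic point of $\nu^{-1}Z'$. There are two cases.

Suppose $\xi$ is also generic in $\nu^{-1}Z$. Then $\operatorname{ht}\xi>i$, so $\mu_\xi(\beta)=\mu_\xi(b)>0$ by (D1). Also $\gamma_\xi=b^{(i)}_\xi-b^{(i)}_\xi=0$.

Otherwise, $\xi$ is a proper specialization of a generic point of $\nu^{-1}Z$. That point is not in $V(y)$, so it has height $i$. By the principal ideal theorem and catenarity, $\operatorname{ht}\xi=i+1$. Since $\gamma_\xi$ has weight $i+1$, (D1) and the associativity formula give
$$\mu_\xi(\gamma)=\chi(\gamma_\xi)=\sum_\eta\mu_\eta(b)\,\ell\big(\mathcal O_\xi/(\eta,y)\big)>0.$$
Here $\eta$ runs over the height $i$ points of $\nu^{-1}Z$ that specialize to $\xi$.

So for large $N$, the class $\beta+N\gamma$ shows that $Z'$ is positive. ∎

**Proposition 7.2.** *Every positive closed set is rich.*

*Proof.* The empty set is rich. We use descending induction on the least height $i$ of a point of $Z$, and keep the notation of Lemma 7.1. By that lemma and induction, $W$ is rich.

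Choose $c\in K_0(X\text{ on }Z)$ whose rational image is a positive multiple of $b^{(i)}$. Every point over $p_k$ is generic in $\nu^{-1}Z$. So (7.1) and Theorem B show that each $c_{p_k}$ is big.

Let $G$ be a coherent sheaf supported in $Z$ whose stalks at the $p_k$ have finite projective dimension. We claim that *there is a surjection $M\to G$ with $M\in\mathbf H_Z$ that splits at each $p_k$.*

Choose $n$ such that each $nc_{p_k}-[G_{p_k}]$ is the class of a module $T_k$ of finite length and finite projective dimension. Choose a coherent sheaf $G'$ supported in $Z$ with $G'_{p_k}=T_k$. By (K2) there is $F\in\mathrm{Perf}_Z$ with $F_{p_k}\cong(G\oplus G')_{p_k}$ for all $k$.

Clearing denominators gives $F(-n')\to G\oplus G'$. This is an isomorphism at the $p_k$ and outside $Z$, hence outside $W$. Lemma 6.2 gives a surjection $M\to G\oplus G'$ that is an isomorphism outside $W$. In particular $M\in\mathbf H_Z$, which proves the claim.

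The claim gives (R2) at the $p_k$. At the other points, (R2) holds because $W$ is rich.

For (R1), let $N$ be supported in $Z$. Choose parameter ideals $\mathfrak a_k\subset\mathcal O_{p_k}$ that kill $N_{p_k}$. Let $J\subset\operatorname{Ann}N$ be the ideal of sections whose germs at the $p_k$ lie in the $\mathfrak a_k$. If a vector bundle $\mathcal E$ surjects onto $N$, then so does $G=\mathcal E/J\mathcal E$, and the claim applies to $G$. ∎

*Proof of Theorem A.*

**(4)⇒(5).** Let $M\in\mathbf H_Z$ have support $Z$. Let $\xi$ be generic in $\nu^{-1}Z$, and put $p=\nu(\xi)$. The minimal free resolution of $M_p$ has length at most $\operatorname{ht}p=\dim\mathcal O_\xi$. Its base change to $\mathcal O_\xi$ has nonzero homology of finite length. So $\mu_\xi(M)>0$ by (D2).

**(5)⇒(3)** follows from Proposition 7.2, and **(3)⇒(2)** is Lemma 2.1.

**(2)⇒(1)** is the derived invariance of nonconnective K-theory [Sch].

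**The assertion about $Z^\circ$.** By what we have proved, the support of any object of $\mathbf H_Z$ is rich. Taking direct sums, every closed subset of $X$ contained in $Z^\circ$ lies in one such support. So $Z^\circ$ is rich, and Lemma 2.1 gives
$$D^b(\mathbf H_Z)=D^b(\mathbf H_{Z^\circ})\simeq\mathrm{Perf}_{Z^\circ}.$$

**(1)⇒(4).** It suffices to show that $Z^\circ=Z$. Suppose not, and choose $p\in Z\setminus Z^\circ$ of maximal height. All proper specializations of $p$ lie in $Z^\circ$.

Let $G$ be a coherent sheaf with support $\overline{\{p\}}$ whose stalk at $p$ is the quotient of $\mathcal O_p$ by a parameter ideal. Then $G$ is perfect outside a closed set $Y\subset Z^\circ$.

By (1) and the assertion about $Z^\circ$, the map $K_{-1}(X\text{ on }Z^\circ)\to K_{-1}(X\text{ on }Z)$ is injective. So, after enlarging $Y$ inside $Z^\circ$, the boundary of
$$[G]\in K_0(X\setminus Y\text{ on }Z\setminus Y)$$
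vanishes in $K_{-1}(X\text{ on }Y)$. By (K2), $G|_{X\setminus Y}$ extends to a perfect complex $F$ on $X$.

Clearing denominators gives $F(-n)\to G$, an isomorphism at $p$. Both sides vanish at every other point outside $Z^\circ$. Lemma 6.2 now gives $M\in\mathbf H_Z$ with $M_p\ne0$. This contradicts $p\notin Z^\circ$. ∎

In mixed characteristic, the implications (5)⇒(3)⇒(2)⇒(1) hold with the same proofs. The whole theorem holds whenever (D2) holds for the local rings of $\tilde X$.

## 8. Applications

*Proof of Corollary C.* Since $\dim R\ge2$, the ring $R$ is normal. Let $U$ be its punctured spectrum. By (K2) and $K_0(R)=\mathbb Z$, a class in $K_0(U\text{ on }Z\cap U)$ comes from $K_0(R\text{ on }Z)$ if and only if it vanishes in $K_0(U)$.

As $U$ is regular, Riemann–Roch [F, 18.3, 20.1] identifies the map $K_0(U\text{ on }Z\cap U)_{\mathbb Q}\to K_0(U)_{\mathbb Q}$ with
$$CH_*(Z\cap U)_{\mathbb Q}\to CH_*(U)_{\mathbb Q}.$$
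Under this identification, the coefficient of $[Z_j]$ is the Euler characteristic at the generic point of $Z_j$. The displayed map is graded, and removing the closed point does not change the Chow group of $R$ in dimension $\dim Z>0$. So (5) is exactly the stated condition. ∎

*Proof of Corollary D.* (a) The rational Chow group of the punctured spectrum is a quotient of
$$CH^*(\mathbb P^1\times\mathbb P^{d-2})_{\mathbb Q}/(\alpha+\beta)=\mathbb Q[\alpha]/(\alpha^2),$$
where $\alpha,\beta$ are the two hyperplane classes. It vanishes in codimension at least two. By Corollary C, every irreducible closed set of codimension at least two is a support; for the closed point, use a parameter ideal. Direct sums give the reducible ones.

Present $R$ by the $2\times2$ minors of the matrix with rows $(x_1,\dots,x_{d-1})$ and $(y_1,\dots,y_{d-1})$. The sets $V(x)$ and $V(y)$ have dimension $d-1$ and meet only at the closed point. Choose modules $M$ and $M'$ of finite projective dimension with supports $V(y,x_1)$ and $V(x,y_1)$. These are the two required modules. Also $M\otimes R/(x)$ has finite length, and $(d-2)+(d-1)>d$ for all $d\ge4$.

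(b) Call the ring $R$, and let $U$ be its punctured spectrum. Where $x_1$ or $x_2$ is invertible, the equations eliminate two of the $y_i$, so $R$ is regular there. Hence $R/(y)=k[x_1,x_2]_{(x)}$ is perfect on $U$. The exact sequence
$$0\to R/(y)\xrightarrow{x_2}R/(y)\to G\to0$$
shows that $[G]=0$ in $K_0(U)$.

By (K2), $G|_U$ extends to a perfect complex $F$ over $R$. Clearing denominators at the one point of $U\cap\operatorname{Supp}G$ gives a morphism $F\to G$ that is an isomorphism on $U$. The closed point is rich. So Lemma 6.2 gives a module $M$ of finite projective dimension whose support is the line $V(y,x_2)$.

For $N=R/(x_1,x_2)$, the module $M\otimes N$ has finite length, and $\dim M+\dim N=1+3>3$. ∎

**The Cohen–Macaulay hypothesis cannot be dropped.** Let $S=k[[a,b,c,d]]$ and $I=(a,b)\cap(c,d)$. Let $R=S\ltimes\Omega$ be the trivial extension by the second syzygy $\Omega$ of $k$. Then $\operatorname{depth}R=2$, and both $a,b$ and $c,d$ are $R$-regular sequences. So $Z=V(IR)$ satisfies (4).

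Suppose (2) holds. Represent the Koszul complex on generators of $I^nR$ by a bounded complex over $\mathbf H_Z$. Its module $M$ of cycles in degree zero lies in $\mathbf H_Z$ and surjects onto $R/I^nR$. For large $m$, the projection $R/I^mR\to R/I^nR$ therefore factors through $M$. Since $\operatorname{pd}M\le2$, this gives
$$H^3_I(R)=\varinjlim\operatorname{Ext}^3_R(R/I^nR,R)=0.$$
But $H^3_I(R)$ has the summand $H^3_I(S)\cong H^4_{\mathfrak m}(S)\ne0$. So (4) does not imply (2) for this ring.
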